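\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cd}{\stackrel{d}{\longrightarrow}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Tracy--Widom fluctuations in the planar stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Wick-ordered heat equation with time-independent planar white noise describes an undirected random polymer. Quastel, Ram\'irez and Vir\'ag found the KPZ equation at time $N$ and distance $N^{3/2}$, and asked for an exponent $\kappa$ such that the fluctuations at distance $N^\kappa$ are Tracy--Widom. We show that every $\kappa\in(9/8,3/2)$ has this property, and that in this range the finite-dimensional distributions of the free energy converge to those of the directed landscape. For $\kappa>3/2$ the fluctuations are Gaussian.
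\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A polymer in a static planar environment can turn back and cross its own past. When it is stretched, it is nevertheless expected to fluctuate like a directed polymer. We prove this, for a polynomial range of stretching, for the Wick-ordered equation
\[
\partial_tu=\tfrac12\Delta u+u\,\xi ,
\]
where $\xi$ is white noise on $\R^2$. Write $u({\rm p};{\rm q};t)$ for the solution at ${\rm q}$ started from $\delta_{\rm p}$, and $u({\rm q},t)$ if ${\rm p}=0$. \citet[Theorems 2 and 3]{QRV} constructed it for all times as
\begin{equation}\label{e:u}
u({\rm p};{\rm q};t)=\frac{e^{-|{\rm q}-{\rm p}|^2/2t}}{2\pi t}\,Z,\qquad
Z=\lim_{k\to\infty}E_Q\exp\sum_{j\le k}\big(m_j\xi_j-\tfrac12m_j^2\big).
\end{equation}
Here $Q$ is the law of the Brownian bridge from ${\rm p}$ to ${\rm q}$ in time $t$. The $m_j$ and $\xi_j$ are the coordinates of its occupation measure and of $\xi$ in an orthonormal basis of bounded functions. The limit holds in $L^1$ and is the same for every such basis.

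The main limit theorem of \citet{QRV} says that $u((0,N^{3/2}t),Nt)$, normalized, converges to the solution of the one-dimensional stochastic heat equation at time $t$. The Tracy--Widom law appears there only after a second limit $t\to\infty$. Their Conjecture 7 predicts a $\kappa_c<3/2$ such that $\log u((0,N^\kappa),N)$ has Tracy--Widom fluctuations for $\kappa\in(\kappa_c,3/2)$, and not for $\kappa<\kappa_c$. They pose the problem of finding even one exponent with this limit. We find an interval of them. Throughout,
\[
T=N^{3-2\kappa}.
\]

\begin{theorem}\label{t:tw}
Let $9/8<\kappa<3/2$. As $N\to\infty$,
\[
\frac{\log u((0,N^\kappa),N)+\frac12N^{2\kappa-1}+\frac1{24}T}{(T/2)^{1/3}}\cd TW_{\rm GUE}.
\]
\end{theorem}

This is a one-point marginal of the next result. Let $\mathcal L$ be the directed landscape of \citet{DOV}, and put $(x,s)_N=(2^{1/3}N^{1-\kappa/3}x,\,N^\kappa s)$.

\begin{theorem}\label{t:dl}
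Let $9/8<\kappa<3/2$. As $N\to\infty$, the field
\[
\Big(\frac2T\Big)^{1/3}\Big[\log u\big((x,s)_N;(y,t)_N;N(t-s)\big)+(t-s)\Big(\frac{N^{2\kappa-1}}2+\frac T{24}\Big)\Big],\quad s<t,
\]
converges to $\mathcal L(x,s;y,t)$ in finite-dimensional distributions.
\end{theorem}

On the other side of $3/2$, our estimates give the central limit theorem anticipated by \citet{QRV}.

\begin{theorem}\label{t:clt}
Let $\kappa>3/2$. As $N\to\infty$,
\[
\frac{\log u((0,N^\kappa),N)+\frac12N^{2\kappa-1}+\log(2\pi N)}{(\pi T/4)^{1/4}}
\]
converges in law to a standard Gaussian.
\end{theorem}

We prove nothing for $\kappa\le9/8$, so the value of $\kappa_c$ remains open.

Theorem \ref{t:dl} is proved by comparison with the KPZ equation at the polynomially large time $T$. Let $z_\sigma(x,s;y,t)$ be the fundamental solution of $\partial_tz=\frac12\partial_y^2z+\sigma z\xi$, where now $\xi$ is read as space-time noise. It has a continuous version satisfying the Chapman--Kolmogorov identity \citep{AJRS}. The only integrable input we need is the theorem of \citet{Wu}: as $T\to\infty$,
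\begin{equation}\label{e:wu}
\Big(\frac2T\Big)^{1/3}\Big[\log z_1(2^{1/3}T^{2/3}x,Ts;2^{1/3}T^{2/3}y,Tt)+\frac{(t-s)T}{24}\Big]\cd\mathcal L(x,s;y,t),
\end{equation}
locally uniformly. For Theorem \ref{t:tw} the one-point case, due to \citet{ACQ}, is enough.

\medskip\noindent{\bf Start of the proof of Theorem \ref{t:dl}.}
For a small fixed $\eta>0$ set
\begin{gather*}
V=N^{\kappa-1},\qquad \sigma=N^{-\eta},\qquad \eps=(\sigma V)^{-2},\qquad n=T/\sigma^4,\\
\Lambda=(\log N)^2,\qquad h=\eps^2\Lambda .
\end{gather*}
Divide time by $\sigma^4V^2$, the horizontal coordinate by $\sigma^2V$ and the vertical one by $\sigma^4V^3$. The path now has covariance $\operatorname{diag}(1,\eps^2)$ and mean vertical speed $1$, and the white noise has strength $\sigma$. The point $(x,s)_N$ becomes
\begin{equation}\label{e:points}
(2^{1/3}T^{2/3}\sigma^{-2}x,\ ns),
\end{equation}
whose first coordinate is $o(n)$.

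We cut the plane into $O(n)$ horizontal blocks of height of order one. In each block the disorder is weak. We show that each block can be replaced by a directed one, at a cost $O(h^{1-\eta})$ in the free energy. Now $n\eps^2/T^{1/3}=N^{6-16\kappa/3+8\eta}$. Since $\kappa>9/8$, we can fix $\eta$ so small that
\begin{equation}\label{e:budget}
\eps\le\sigma,\qquad nh^{1-\eta}=o(T^{1/3}).
\end{equation}
The proof is completed in Section \ref{s:proofs}.

\medskip
Three effects could each cost about $\eps$ per block, which would restrict the result to $\kappa>6/5$. First, the path backtracks across the boundary between blocks. We delete the noise in thin gaps, and an average over the positions of the gaps shows that this is cheap. Second, the times spent in the blocks fluctuate and have a prescribed sum. Their first-order effect has mean zero. Third, two planar paths intersect differently at short distances than two directed paths. The correction from pairs of points that they visit in the same order cancels exactly against the one from pairs visited in opposite orders (Lemma \ref{l:cancel}).

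\subsection{History}
\citet{QRV} is the closest earlier work. From it we take the model, the expression of intersection moments as $L^2$ norms, and the idea of restoring second moments by discarding atypical paths. Before \eqref{e:wu}, convergence of the KPZ equation to the KPZ fixed point was shown by \citet{QS} and \citet{Virag}. For stretched undirected polymers in the diffusive regime see \citet{IV}.

For directed lattice polymers of length $\ell$ at inverse temperature $\ell^{-a}$, \citet{AKQ} obtained the KPZ equation at $a=1/4$. Tracy--Widom limits for $a<1/4$ were derived by Lindeberg replacement by \citet{KQ}, under moment matching, and by \citet{Ransford} for general weights and $a>1/5$. Ransford predicted that his theorem extends to $a>2/17$; see \citet{Agarwal} on this range. Our use of replacement, and of windows in which the disorder is weak, follows these works, although we replace whole blocks rather than single weights. After scaling to unit speed, our range of $\kappa$ corresponds to $1/10<a<1/4$.

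\subsection{Structure of the article}
Section \ref{s:prelim} bounds intersection local times. Section \ref{s:gaps} removes the noise from the gaps, and Section \ref{s:block} studies a single block. Section \ref{s:moments} compares planar and directed moments. Section \ref{s:harnack} gives a Harnack inequality for products of block kernels. The theorems are proved in Section \ref{s:proofs}.

A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$, and \emph{whp} means with probability tending to one. Constants $c,C$ do not depend on $N$, which is always large. Let $q_t$ be the centered Gaussian density of variance $t$. In the new units, Brownian motion with drift $(0,1)$ has transition density
\[
p_t(x,y)=q_t(x)\,q_{\eps^2t}(y-t).
\]
From here on all planar Brownian motions and bridges have covariance $\operatorname{diag}(1,\eps^2)$.

\section{Partition functions and intersection local time}\label{s:prelim}

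\subsection{Projections}
A \emph{grid} is a partition of the plane into horizontal bands, each cut into congruent rectangles called cells. We write $\Pi$ both for a grid and for averaging over its cells. Let $O$ be the occupation measure of a path $\omega$. For a union $S$ of bands and a finite measure $\mu$ on paths, set
\[
Z^\Pi_S(\mu)=\int\exp\Big\{\sigma\langle\one_S\Pi O,\xi\rangle-\frac{\sigma^2}2\|\one_S\Pi O\|_2^2\Big\}d\mu,\qquad
\alpha^\Pi_S(\omega,\omega')=\int_S\Pi O\,\Pi O'.
\]
We drop $S$ if it is the whole plane. The second moment of $Z_S^\Pi(\mu)$ is $\iint e^{\sigma^2\alpha^\Pi_S}d\mu\,d\mu$.

The integrand of $Z^\Pi_S$ is the \emph{weight} of the path. Since $\Pi O\ge0$, the weight of a concatenation is at most the product of the weights of its pieces. Equality holds if no two pieces spend time in the same cell of $S$.

Let $L(\omega)=\sup_IO(\R\times I)/|I|$, the supremum over intervals. This is the maximal local time of the vertical coordinate.

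\begin{lemma}\label{l:alpha}
Let $\omega=(X,Y)$ have duration $\tau$, where $X$ is a Brownian bridge with any endpoints and $Y$ is any continuous process independent of $X$. For every fixed path $\omega'$, every grid and every $\lambda\ge0$,
\[
E(\alpha^\Pi)^m\le L(\omega')^m(2\tau)^{m/2}\Gamma(1+m/2),\qquad Ee^{\lambda\alpha^\Pi}\le Ce^{\lambda^2L(\omega')^2\tau}.
\]
\end{lemma}

\begin{proof}
We have $\alpha^\Pi=\int_0^\tau\Pi O'(X_s,Y_s)ds$, and $\int\Pi O'(x,y)dx\le L(\omega')$ for every $y$. Condition on $Y$ and expand the $m$th power. Bound the density of $(X_{s_1},\dots,X_{s_m})$ by its maximum, which is the density at the origin for the bridge from $0$ to $0$. This gives $E(\alpha^\Pi)^m\le L(\omega')^mE\ell^m$, where $\ell$ is the local time of that bridge at $0$. Both claims follow from $P(\ell>v)=e^{-v^2/2\tau}$.
\end{proof}

Every path measure below is dominated by a mixture of laws of this type, with $L<\infty$ almost surely. Fix a refining sequence of grids with mesh tending to zero. Along it $Z^\Pi_S(\mu)$ is a martingale. It is bounded in $L^2$ once $L$ and the duration are truncated, and truncation changes it in $L^1$ by the discarded mass. So it converges almost surely and in $L^1$ to a limit $Z_S(\mu)$. For a bridge, $Z(Q)$ is the rescaled partition function in \eqref{e:u}: bases beginning with normalized cell indicators show that the two have the same conditional expectations given finitely many cells.

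Since $Z^\Pi_S(\mu)$ is a conditional expectation of both $Z(\mu)$ and $Z_S(\mu)$, Markov's inequality gives
\begin{equation}\label{e:markov}
\max\{Z(\mu),Z_S(\mu)\}\le NZ^\Pi_S(\mu)\quad\text{with probability at least }1-2/N.
\end{equation}

Let $\rho_m$ be the density of $\iint_{s_1<\dots<s_m}\delta_{(\omega(s_1),\dots,\omega(s_m))}\,ds\,d\mu$, and let $I_m$ be the multiple Wiener integral. If $L$ and the duration are bounded, then $Z_S(\mu)=\sum_m\sigma^mI_m(\one_{S^m}\rho_m)$. In all cases, symmetrizing the nonnegative function $\rho_m$ gives
\begin{equation}\label{e:chaos}
\|\one_{S^m}\rho_m\|_2^2\le m!\,EI_m(\one_{S^m}\rho_m)^2=\lim_\Pi\iint(\alpha_S^\Pi)^md\mu\,d\mu\le m!^2\|\one_{S^m}\rho_m\|_2^2 .
\end{equation}

\subsection{Good paths}
We pass from Brownian motion to bridges by \emph{halving}. The first half of a planar bridge has density at most $2$ with respect to Brownian motion of the same mean velocity, as one sees from the laws of the midpoint. The same applies to the reversed bridge.

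\begin{lemma}\label{l:L}
For a Brownian motion or bridge of duration $\tau$ and mean vertical speed $\nu>0$,
\[
P(\nu L>\lambda)\le C(1+\nu^2\tau/\eps^2)e^{-c\lambda}.
\]
\end{lemma}

\begin{proof}
By halving and scaling, consider standard Brownian motion with unit drift up to time $t=\nu^2\tau/\eps^2$. It stays in $[-\lambda,2t+\lambda]$ except with probability $Ce^{-c\lambda}$. View it as part of a path started at $-\lambda$. By the Ray--Knight theorem \citep[Chapter V]{BS}, the total local time of that path at levels above $-\lambda$ is the squared norm of a stationary planar Ornstein--Uhlenbeck process. Its supremum on a unit interval has an exponential tail. Take a union bound.
\end{proof}

From now on $\Pi$ is a grid whose cells have sides in $[r,2r]$, where $r=e^{-\Lambda}$, and $\Pi'$ denotes a refinement. A path is \emph{$k$-good} if
\[
L\le k\Lambda\qquad\text{and}\qquad\|\Pi O\|_\infty\le k\Lambda^3/\eps .
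\]

\begin{lemma}\label{l:good}
Brownian motion with drift $(\lambda,\pm1)$, $|\lambda|\le N^C$, run for time at most $N^C$, is $1$-good except with negligible probability.
\end{lemma}

\begin{proof}
Lemma \ref{l:L} handles $L$. From any starting point, the expected time spent in a cell of area $A$ is at most $\int_0^{N^C}\min(1,A/\eps s)\,ds\le C\Lambda A/\eps$. By Khasminskii's lemma this time exceeds $\Lambda^3A/\eps$ with probability at most $2e^{-c\Lambda^2}$. Except with negligible probability the path stays in a box containing $N^Ce^{2\Lambda}$ cells.
\end{proof}

\begin{lemma}\label{l:fine}
Let $Q$ be the law of a bridge of duration at most $N^C$. For all even $k$ and all $\Pi'$,
\[
\|\alpha^{\Pi'}-\alpha^\Pi\|_{L^k(Q^{\otimes2})}\le k^2N^{C}r^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\Delta=\Pi'-\Pi$, an orthogonal projection. For independent random measures,
\[
E\langle\Delta O_1,\Delta O_2\rangle^k=\langle\Delta^{\otimes k}EO_1^{\otimes k},\Delta^{\otimes k}EO_2^{\otimes k}\rangle .
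\]
By Cauchy--Schwarz and halving, it suffices to bound $\|\Delta^{\otimes k}EO^{\otimes k}\|_2^2\le k!^2\|\Delta^{\otimes k}\rho_k\|_2^2$ for Brownian motion with drift, run for time $\tau\le N^C$.

The Poincar\'e inequality on cells and interpolation give $\|\Delta\varphi\|_2\le Cr^{1/4}\|\varphi\|_{H^{1/4}}$, and this bound tensorizes. For frequencies $\lambda_j\in\R^2$ let $\bar\lambda_j=\lambda_j+\dots+\lambda_k$. Inserting the factor $e^{1-s_k/\tau}\ge1$ and integrating the time increments over $(0,\infty)$ gives
\[
|\hat\rho_k(\lambda)|\le e\prod_j\big(\tau^{-1}+\eps^2|\bar\lambda_j|^2/2\big)^{-1}\le N^{Ck}\prod_j(1+|\bar\lambda_j|)^{-2}.
\]
Also $\prod_j(1+|\lambda_j|)^{1/2}\le\prod_j(1+|\bar\lambda_j|)$. Since $(1+|\lambda|)^{-3}$ is integrable on $\R^2$, we get $\|\Delta^{\otimes k}\rho_k\|_2^2\le(N^Cr^{1/2})^k$.
\end{proof}

\section{Removing the noise from thin gaps}\label{s:gaps}

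Fix finitely many pairs of endpoints of the form \eqref{e:points}. Cut the plane into horizontal \emph{slabs} with heights in $[1,2]$, so that every endpoint lies on a slab boundary. Cut each slab into $\lfloor1/h\rfloor$ equal \emph{rows}, whose heights then lie in $[h,3h]$. Choose $\Pi$ to subdivide the rows.

A system of \emph{levels} consists of the heights of the endpoints, together with one row boundary in the middle half of each slab between the lowest and highest endpoint. The \emph{gap} of a level is the union of the two adjacent rows, and $\cN$ is the complement of all gaps. A \emph{block} is the region between consecutive levels. There are $O(n)$ blocks, with heights in $[1/4,3]$.

For one of the pairs, let $Q$ be the bridge law. Let $\mu$ be its restriction to $4$-good paths contained in $[-n^2,n^2]^2$. By Lemmas \ref{l:alpha} and \ref{l:good}, $\mu$ has mass $1-o(1)$, and for every $\Pi'$
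\begin{equation}\label{e:second}
\iint e^{2\sigma^2\alpha^{\Pi'}}d\mu\,d\mu\le Ce^{C\sigma^4\Lambda^2n}\le e^n .
\end{equation}

\begin{proposition}\label{p:gaps}
There is a deterministic system of levels such that, for each pair, whp
\[
Z(Q)\ge e^{-\Lambda(nh+1)}Z_\cN(\mu).
\]
\end{proposition}

Let $w$ be a function with values in $[0,1]$ that is constant on rows. Define $Z_w$ like $Z^\Pi(\mu)$, with $\sqrt w\,\Pi O$ in place of $\Pi O$. It depends on finitely many Gaussian variables. Let $\langle\cdot\rangle_w$ denote the average over independent samples from the corresponding normalized polymer measure.

The first bound in the next lemma is Talagrand's concentration argument, used for polymers by \citet{CH}.

\begin{lemma}\label{l:apriori}
Uniformly in $w$, we have $E(\log Z_w)^-\le Cn$ and $\sigma^2E\langle\alpha^\Pi\rangle_w\le Cn$.
\end{lemma}

\begin{proof}
Let $\mathcal D=Z_w^2\langle e^{\sigma^2\alpha^\Pi}\rangle_w$. By \eqref{e:second}, $EZ_w^2\le E\mathcal D\le e^n$. By Jensen's inequality,
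\begin{equation}\label{e:grad}
|\nabla\log Z_w|^2\le\sigma^2\langle\alpha^\Pi\rangle_w\le\log\mathcal D-2\log Z_w .
\end{equation}
The Paley--Zygmund and Markov inequalities show that $\mathcal A=\{Z_w\ge1/4,\ \mathcal D\le32e^{2n}\}$ has probability at least $e^{-n}/32$. On $\mathcal A$ the gradient has norm at most $\sqrt{3n}$. Since $\log Z_w$ is convex in the Gaussian variables,
\[
\log Z_w\ge-\log4-\sqrt{3n}\,\operatorname{dist}(\cdot,\mathcal A).
\]
Gaussian concentration bounds the mean of the distance by $C\sqrt n$. This gives the first claim. Taking expectations in \eqref{e:grad} gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gaps}]
{\bf Fine scales.} Given the averages of $\xi$ over the cells of $\Pi$, the variable $Z^{\Pi'}(\mu)$ has mean $Z^\Pi(\mu)$ and variance
\[
Z^\Pi(\mu)^2\big\langle e^{\sigma^2(\alpha^{\Pi'}-\alpha^\Pi)}-1\big\rangle_1\le(e^{\sigma^2}-1)Z^\Pi(\mu)^2+\mathcal Y .
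\]
Here $\mathcal Y\ge0$ comes from the pairs of paths with $\alpha^{\Pi'}-\alpha^\Pi>1$, so that
\[
E\mathcal Y\le\iint\one(\alpha^{\Pi'}-\alpha^\Pi>1)\,e^{\sigma^2\alpha^{\Pi'}}d\mu\,d\mu\le e^{-4n^2}.
\]
We used Cauchy--Schwarz, \eqref{e:second}, and Lemma \ref{l:fine} with $k=2\lceil n^2\rceil$. By Lemma \ref{l:apriori}, $Z^\Pi(\mu)\ge e^{-n^2}$ whp. All bounds are uniform in $\Pi'$, so Chebyshev's inequality gives
\begin{equation}\label{e:fine}
Z(Q)\ge Z(\mu)\ge Z^\Pi(\mu)/2\quad\text{whp}.
\end{equation}

{\bf Gaps.} For a row $R$, goodness gives $0\le\alpha_R\le48\eps\Lambda^5\le1$, where $\alpha_R=\alpha^\Pi_R$. Let $F\ge0$ be a bounded function of two paths, and let superscripts label the samples. Gaussian integration by parts gives
\begin{align*}
\partial_{w_R}E\log Z_w&=-\tfrac12\sigma^2E\langle\alpha_R\rangle_w,\\
\partial_{w_R}E\langle F\rangle_w&=\sigma^2E\big\langle F^{12}(\alpha_R^{12}-2\alpha_R^{13}-2\alpha_R^{23}+3\alpha_R^{34})\big\rangle_w .
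\end{align*}
By the second formula, changing $w$ on at most four rows changes $E\langle F\rangle_w$ by at most a constant factor.

Choose the level in each slab $\Sigma_i$ uniformly among the allowed ones, independently, and call its gap $\Gamma_i$. Let $\bar E$ include the average over these choices. Let $w$ equal $\vartheta\in[0,1]$ on all gaps and $1$ elsewhere. Let $w^i$ be obtained by resampling $\Gamma_i$. Then $w^i$ has the law of $w$ and is independent of $\Gamma_i$, so
\[
\bar E\langle\alpha_{\Gamma_i}\rangle_w\le C\bar E\langle\alpha_{\Gamma_i}\rangle_{w^i}\le Ch\,\bar E\langle\alpha_{\Sigma_i}\rangle_{w}.
\]
Sum over $i$ and apply Lemma \ref{l:apriori}. The gaps at the endpoints contribute $O(1)$. Integrating the first formula in $\vartheta$ yields
\[
\bar E\log\big(Z^\Pi_\cN(\mu)/Z^\Pi(\mu)\big)\le C(nh+1).
\]
For each choice of levels the expectation over the noise is nonnegative. So one choice satisfies this bound, with a larger $C$, for all pairs at once. The inverse ratio has mean one, so the negative part of the logarithm has mean at most one. Thus the logarithm is $O(nh+1)$ in $L^1$. Combine this with \eqref{e:fine} and \eqref{e:markov}.
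\end{proof}

\section{A single block}\label{s:block}

Fix the levels of Proposition \ref{p:gaps}. Consider one block, translated to $\tilde S=\R\times[0,d]$, and let $S=\tilde S\cap\cN$. For $z=(x,y)$ define
\[
G(z)=\int_0^\infty p_t(z)\,dt,\qquad H(z)=\int_0^\infty\frac yt\,p_t(z)\,dt,\qquad q(z)=q_y(x)\one(y>0).
\]
Start Brownian motion with drift $(0,1)$ at $(x,0)$, and stop it on reaching height $d$. Its final position $x'$ and duration $\tau$ have density $f=(d/\tau)\,p_\tau(x'-x,d)$. Let $Q_{x,x',\tau}$ be the conditional law of the path. Lemma \ref{l:alpha} applies to this law.

The path is \emph{admissible} if it is $1$-good, stays above height $-h$, and stays within horizontal distance $\Lambda$ of its start. The probability of reaching $-h$ is at most $e^{-2\Lambda}$. With Lemma \ref{l:good}, this shows that the unconditioned path is admissible except with negligible probability.

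For a union of rows $U$ with $S\subset U\subset\cN$, put
\[
A^{\Pi'}_U(x,x')=\int f\,Z_U^{\Pi'}(Q_{x,x',\tau})\,d\tau,\qquad A^-(x,x',\tau)=f\,Z_S(\one_{\rm adm}Q_{x,x',\tau}).
\]
Let $A_U=\liminf A_U^{\Pi'}$ along the refining sequence, and set $f=A^-=0$ for $\tau\le0$. Call a kernel $K$ \emph{tame} if
\[
e^{-\sqrt\sigma}q_d(x'-x)\le K(x,x')\le e^{\sqrt\sigma}q_d(x'-x)\qquad\text{for all }x,x'.
\]
The \emph{block kernel} $K(x,x')$ is the point of this interval nearest to $A_S(x,x')$. It depends only on the noise in the block. We approximate it by
\[
A^{(M)}(x,x')=\sum_{m=0}^M\sigma^mI_m\Big(\one_{S^m}\prod_{j=1}^{m}G(z_j-z_{j-1})\,H(z_{m+1}-z_m)\Big),
\]
where $z_0=(x,0)$ and $z_{m+1}=(x',d)$. Errors are measured in the norm
\[
\tn F=\sup_xE\int e^{2|x'-x|}|F(x,x')|\,dx',
\]
with a further integral over $\tau\in\R$ if $F$ depends on $\tau$. Let $\gamma(\tau)=q_{\eps^2d}(\tau-d)$.

\begin{proposition}\label{p:block}
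For every $D$ and every large enough fixed $M$,
\[
\tn{A_U-K}+\tn{A^{(M)}-K}+\tn{A^--K\gamma(1+\theta)}\le CN^{-D}.
\]
Here $\theta(x,x',\tau)$ is a random function with $|\theta|\le C\eps\Lambda^3$ and $\int\theta\gamma\,d\tau=0$.
\end{proposition}

\begin{proof}
{\bf Chaos kernels.} Write $z_j=(x_j,y_j)$ and $|(x,y)|_\eps^2=x^2+y^2/\eps^2$. For $s_0+\dots+s_m=1$ let
\[
\cE=\sum_{j=0}^m\frac{|z_{j+1}-z_j|_\eps^2}{2s_j}-\frac{|z_{m+1}-z_0|_\eps^2}2=\sum_{j=0}^m\frac{|z_{j+1}-z_j-s_j(z_{m+1}-z_0)|_\eps^2}{2s_j}.
\]
The ordinary bridge from $z_0$ to $z_{m+1}$ in time $\tau$ has $m$-point density
\[
\rho^{\rm br}_m(\tau)=(2\pi\eps)^{-m}\int e^{-\cE/\tau}\prod_js_j^{-1}\,ds,
\]
where the integral is over the simplex. This increases with $\tau$. For $\tau\ge d$ apply \eqref{e:chaos} and Lemmas \ref{l:alpha} and \ref{l:L}. It follows that $\|\rho_m^{\rm br}(\tau)\|_2\le C((1+\tau)\Lambda)^m$ for all $\tau$.

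By the reflection principle, on $S^m$ the $m$-point density $\rho_m^{\rm fp}$ of $Q_{x,x',\tau}$ is obtained by inserting in this integral the factor
\[
\zeta\prod_{j<m}(1-e^{-\cE_j/\tau}),\qquad\zeta=\frac{d-y_m}{d\,s_m},\qquad\cE_j=\frac{2(d-y_j)(d-y_{j+1})}{\eps^2s_j}.
\]
Let $\rho_m^*$ be obtained by inserting $\zeta\one_{S^m}$ only. Since $d-y_m\ge\eps^2$, the last summand in the second formula for $\cE$ is at least $(\zeta-1)^2/8\zeta$. Hence $\zeta\le C(1+\cE)$.

Adding $\cE_j$ to the first formula replaces the increment $y_{j+1}-y_j$ by $2d-y_j-y_{j+1}$. The vertical increments then sum to at least $d+2h$, and Cauchy--Schwarz gives $\cE+\cE_j\ge2dh/\eps^2\ge\Lambda/2$. Therefore, on $S^m$,
\begin{equation}\label{e:rho}
\rho_m^*+\tau|\partial_\tau\rho_m^*|\le C(1+\tau)\rho_m^{\rm br}(2\tau),\qquad
0\le\rho_m^*-\rho_m^{\rm fp}\le me^{-\Lambda/4\tau}\rho_m^*(2\tau).
\end{equation}
Put $W=\sum_{m\le M}\sigma^mI_m(\rho^*_m)$. By construction, $\int fW\,d\tau=A^{(M)}$.

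{\bf Truncation.} Let $\tau\le4$ and $\delta=Q_{x,x',\tau}(\text{not admissible})$. By Lemma \ref{l:alpha} and \eqref{e:chaos}, the chaoses of order above $M$ in $Z_S(\one_{\rm adm}Q_{x,x',\tau})$ have total $L^2$ norm at most $C(\sigma\Lambda)^M$. For $m\le M$, \eqref{e:chaos} and Cauchy--Schwarz show that the inadmissible paths contribute at most $C(\delta\|\rho^*_{2m}\|_2)^{1/2}$ to the $m$th chaos. With \eqref{e:rho},
\[
\|Z_S(\one_{\rm adm}Q_{x,x',\tau})-W\|_{2}\le C(\sigma\Lambda)^M+\Lambda^C(\delta^{1/2}+e^{-\Lambda/16}).
\]
Integrate against $e^{2|x'-x|}f$. The integral of $\delta^{1/2}$ is negligible. So is the contribution of $\tau>4$, because $\|W\|_2\le((2+\tau)\Lambda)^C$. Thus $\tn{A^--fW}\le N^{-D}$ for large $M$.

{\bf Dependence on the duration.} The complement of the set $\{|x'-x|\le\Lambda,\ |\tau-d|\le\eps\Lambda\}$ contributes negligibly to all our norms. On this set $f=q_d\gamma\,(1+O(\eps\Lambda^3))$, and \eqref{e:rho} gives
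\[
\|W(d)-1\|_2\le\sigma\Lambda^C,\qquad\|W(\tau)-W(d)\|_2\le\sigma\eps\Lambda^C .
\]
By hypercontractivity the same bounds hold in every $L^k$. So at each point of the set, $|W(d)-1|\le\sqrt\sigma/2$ and $|W(\tau)-W(d)|\le\eps$, except with negligible probability.

Let $W^*$ be the point of $[1-\sqrt\sigma/2,1+\sqrt\sigma/2]$ nearest to $W(d)$. Let $\theta^*=fW/(q_d\gamma W^*)-1$ when this has modulus at most $C\eps\Lambda^3$, and $\theta^*=0$ otherwise. By Cauchy--Schwarz, $\tn{fW-q_d\gamma W^*(1+\theta^*)}$ is negligible. Set
\[
\bar\theta=\int\theta^*\gamma\,d\tau,\qquad K^*=q_dW^*(1+\bar\theta),\qquad1+\theta=\frac{1+\theta^*}{1+\bar\theta}.
\]
Then $K^*$ is tame, $\theta$ has the stated properties, and the last two bounds of the proposition hold with $K^*$ in place of $K$.

Admissible paths meet $U$ only in $S$. So $A_U-\int A^-d\tau$ is nonnegative, and its mean is the endpoint density of the inadmissible paths. Its norm is therefore negligible, and $\tn{A_U-K^*}\le CN^{-D}$. Finally, $|K-K^*|\le|A_S-K^*|$ because $K^*$ is tame.
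\end{proof}

\begin{lemma}\label{l:sup}
If $\Pi'$ is fine enough, then with probability $1-O(n^{-2})$,
\[
e(x):=\int e^{2|x'-x|}|A_U^{\Pi'}-K|(x,x')\,dx'\le1/n\qquad\text{for all }|x|\le n^2 .
\]
\end{lemma}

\begin{proof}
A path collects no weight before it leaves the gap in which it starts. So $A_U^{\Pi'}(x,x')$ is the integral of a nonnegative function against the exit distribution of the gap from $(x,0)$. In the coordinates $(x/\eps,y/\eps^2)$ the generator is a multiple of $\frac12\Delta+\partial_y$, and the gap has half-width at least $1$. The gradient estimate for positive solutions gives
\begin{equation}\label{e:lip}
|\partial_xA_U^{\Pi'}|\le C\eps^{-1}A_U^{\Pi'}.
\end{equation}
This Lipschitz bound on the logarithm passes to $A_S$. Hence $|\partial_xK|\le C(\eps^{-1}+|x'-x|)q_d(x'-x)$, and $|e'|\le C\eps^{-1}(1+e)$.

It therefore suffices to show $e\le1/2n$ on a net of mesh $\eps/n^2$. The net has $N^C$ points. For $\Pi'$ fine enough, Proposition \ref{p:block} gives $Ee(x)\le CN^{-D}$ at each of them. Take $D$ large.
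\end{proof}

For the directed model, let $\tilde A(x,x')=z_\sigma(x,0;x',d)$, and let $\tilde K$ be the nearest tame kernel. The truncated chaos expansion $\tilde A^{(M)}$ of $\tilde A$ is given by the formula for $A^{(M)}$, with $q$ in place of $G$ and $H$, and $\tilde S$ in place of $S$.

\begin{lemma}\label{l:directed}
Except with negligible probability, $\tilde K=\tilde A$ on $[-n^2,n^2]^2$. For every $D$ and large enough $M$, $\tn{\tilde A^{(M)}-\tilde K}\le CN^{-D}$.
\end{lemma}

\begin{proof}
Consider $\tilde A/q_d$ at two arguments differing by $(v,v')$. The expected product is $Ee^{\sigma^2\ell}$, where $\ell$ is the local time at zero of the difference of two independent bridges. Its law is
\[
P(\ell>l)=\exp\big\{-[(|v|+|v'|+2l)^2-(v-v')^2]/4d\big\}.
\]
So in $L^2$ the field $\tilde A/q_d-1$ has norm at most $C\sigma$, its increments have norm at most $C\sigma(|v|+|v'|)^{1/2}$, and its chaoses above order $M$ have norm at most $C\sigma^M$. By hypercontractivity, the $L^k$ norms are bounded by the $L^2$ norms with $\sigma$ replaced by $\sqrt{k-1}\,\sigma$. Kolmogorov's criterion then bounds the supremum of $|\tilde A/q_d-1|$ on any unit square by $C_k\sigma$ in $L^k$. Both claims follow from Markov's inequality.
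\end{proof}

\section{Comparison of moments}\label{s:moments}

Call a positive function $\phi$ \emph{regular} if $\phi(x)\le C_0e^{2|x-x'|}\phi(x')$ for all $x,x'$. Here $C_0$ is the absolute constant provided by Lemma \ref{l:harnack}.

\begin{proposition}\label{p:moments}
Fix $k$ and $M$. Let $\phi_j,\psi_j$ be deterministic regular functions with $\int\phi_j\psi_j\le C$. Then
\[
E\prod_{j=1}^k\langle\phi_j,A^{(M)}\psi_j\rangle=E\prod_{j=1}^k\langle\phi_j,\tilde A^{(M)}\psi_j\rangle+O(h^{1-\eta}),
\]
and both expectations are $O(1)$, uniformly in the functions.
\end{proposition}

\subsection{The Green function}
Let $\|z\|=|x|+|y|^{1/2}$. The function $\|z\|^{-a}$ is locally integrable if $a<3$.

\begin{lemma}\label{l:green}
For $0\le\vartheta\le2$ and $z\neq0$,
\[
G(z)+q(z)\le C\|z\|^{-1},\qquad|G(z)-q(z)|\le C\eps^\vartheta\|z\|^{-1-\vartheta}.
\]
For $|y|\le10$, both bounds hold with an extra factor $e^{-B|x|}$, for any fixed $B$. For $y\ge\eps^2$, all this holds with $H$ in place of $G$.
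\end{lemma}

\begin{proof}
It suffices to treat $\vartheta=2$. Let $\varrho=(y^2+\eps^2x^2)^{1/2}$. In terms of modified Bessel functions,
\[
G=\frac{e^{y/\eps^2}}{\pi\eps}{\rm K}_0(\varrho/\eps^2),\qquad H=\frac y\varrho\,\frac{e^{y/\eps^2}}{\pi\eps}{\rm K}_1(\varrho/\eps^2).
\]
Put $G_0=(2\pi\varrho)^{-1/2}e^{-(\varrho-y)/\eps^2}$. The standard Bessel estimates give $G\le G_0$. For $\varrho\ge\eps^2$ they also show that $G$ and $\varrho H/y$ equal $G_0(1+O(\eps^2/\varrho))$.

Suppose $y\ge\eps|x|$. Then $y\le\varrho\le\sqrt2y$ and $\varrho-y\le\eps^2x^2/2y$. We can write $G_0=(2\pi\varrho)^{-1/2}e^{-x^2/(\varrho+y)}$, and this expression becomes $q$ when $\varrho$ is replaced by $y$. The mean value theorem gives
\[
G\le Cy^{-1/2}e^{-x^2/4y},\qquad|G-q|\le C\eps^2y^{-3/2}e^{-x^2/4y},
\]
and likewise for $H$. These imply the claims.

Suppose $y<\eps|x|$. We bound $G_0$ and $q$ separately. With $v=\varrho/\eps^2$ we have $\varrho-y\ge\varrho/4$, so $\|z\|G_0\le C(1+\sqrt v)e^{-v/4}$. With $v=x^2/y$ and $y>0$ we have $\|z\|q\le C(1+\sqrt v)e^{-v/2}$. In both cases $\|z\|/\eps\le v+\sqrt v$, and $e^{-v/8}\le Ce^{-B|x|}$ when $|y|\le10$. The claims follow.
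\end{proof}

\begin{lemma}\label{l:cancel}
Let $b_+(z)=G(z)^2-q(z)^2$ and $b_-(z)=G(z)G(-z)$. Then
\[
\int_{\R^2}(b_++b_-)\,dz=0,\qquad\int_{|y|\le3}(b_++b_-)\,dz=O(\eps^2).
\]
\end{lemma}

\begin{proof}
Since $q(z)q(-z)=0$, Lemma \ref{l:green} gives
\begin{equation}\label{e:b}
|b_\pm(z)|\le C\eps^\vartheta\|z\|^{-2-\vartheta},\qquad0\le\vartheta\le2 .
\end{equation}
So $b_\pm$ are integrable, and the second claim follows from the first.

Let $\beta=(1+\eps^2\lambda^2)^{1/2}$. The Fourier transforms in $x$ are
\[
\hat G(\lambda,y)=\beta^{-1}e^{(y-\beta|y|)/\eps^2},\qquad\hat q(\lambda,y)=e^{-\lambda^2y/2}\one(y>0).
\]
The integrals over $y$ of $\hat G^2$, $\hat q^2$ and $\hat G(\lambda,y)\hat G(\lambda,-y)$ are $1/(\beta\lambda^2)$, $1/\lambda^2$ and $\eps^2/\beta^3$. Since $\beta\hat G\ge\hat q$, we have $|\hat G^2-\hat q^2|\le(2\beta^2-1)\hat G^2-\hat q^2$, whose integral over $y$ is bounded near $\lambda=0$. So Fubini's theorem applies, and by Plancherel's identity
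\[
2\pi\int(b_++b_-)=\int_\R\Big(\frac1{\beta\lambda^2}-\frac1{\lambda^2}+\frac{\eps^2}{\beta^3}\Big)d\lambda=\int_\R\frac d{d\lambda}\Big(\frac{1-\beta^{-1}}\lambda\Big)d\lambda=0.\qedhere
\]
\end{proof}

\subsection{Diagrams}
We need the following case of the power counting theorem of \citet{Weinberg}.

\begin{lemma}\label{l:power}
Consider a connected multigraph without loops, with exponents $a_e\ge0$ on its edges. Suppose that
\begin{equation}\label{e:power}
\sum_{e\subset\mathcal V}a_e<3(|\mathcal V|-1)\qquad\text{for every vertex set with }|\mathcal V|\ge2 .
\end{equation}
Place the vertices in $\R^2$ with one of them fixed, and let $z_e$ be the difference along $e$. Then $\prod_e\|z_e\|^{-a_e}e^{-|x_e|}\one(|y_e|\le10)$ is integrable.
\end{lemma}

\begin{proof}
Choose $a<3$ such that the left side of \eqref{e:power} is always at most $a(|\mathcal V|-1)$. Let $\mathcal T$ be a minimal spanning tree for the lengths $\|z_e\|$. For each $s$, the edges of length at most $s$ have the same components as the edges of $\mathcal T$ of length at most $s$. Hence
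\[
\sum_{\|z_e\|\le s}a_e\le a\,\#\{e\in\mathcal T:\|z_e\|\le s\}.
\]
Integrating against $ds/s$ on $(0,1)$ gives $\prod_e\|z_e\|^{-a_e}\le\prod_{e\in\mathcal T}(\|z_e\|\wedge1)^{-a}$. Now integrate along $\mathcal T$ and sum over the possible trees.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:moments}]
Fix the chaos order $m_j$ of each factor. By Lemma \ref{l:green}, a factor with $m_j=0$ is bounded and differs from its directed version by $O(\eps^2)$. So assume all $m_j\ge1$. Up to a power of $\sigma$, a factor is then
\[
I_m\big(\one_{S^m}\Phi(z_1)G(z_2-z_1)\cdots G(z_m-z_{m-1})\Psi(z_m)\big),
\]
with \emph{legs}
\[
\Phi(z)=\int\phi(x')G(z-(x',0))dx',\qquad\Psi(z)=\int H((x',d)-z)\psi(x')dx'.
\]
Define $\tilde\Phi,\tilde\Psi$ using $q$ instead, and let $\delta(z)=\min(y,d-y)$. Lemma \ref{l:green} and the derivative bounds for the heat kernel give
\begin{align}
\tilde\Phi(z)&\le C\phi(x),&&z\in\tilde S,\notag\\
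|\Phi(z)-\tilde\Phi(z)|&\le C\phi(x)\,\eps^2/\delta(z),&&z\in S,\label{e:leg1}\\
|\tilde\Phi(z')-\tilde\Phi(z)|&\le C\phi(x)e^{2|x'-x|}\big(\|z'-z\|/\sqrt{\delta(z)}\big)^{1-\eta},&&z,z'\in\tilde S.\label{e:leg2}
\end{align}
The same bounds hold for $\Psi$. Note that $\delta\ge h$ on $S$.

By Wick's formula, the expectation is a sum over perfect matchings of the variables in which no two variables of the same factor are matched. Each matching gives a \emph{diagram}. Its vertices are the matched pairs, and its edges are the functions $G$. The edges of one factor form a simple path, and each vertex lies on two different paths. Hence
\begin{equation}\label{e:count}
\text{a nonempty vertex set $\mathcal V$ spans at most $2(|\mathcal V|-1)$ edges.}
\end{equation}

{\bf The basic bound.} Choose a root $z_*$ in each connected component. By regularity, we may move the arguments of all $\phi_j,\psi_j$ of that component to $x_*$. This costs a factor $e^{C|x_e|}$ on each edge, which Lemma \ref{l:green} absorbs. The functions $\phi_j\psi_j$ are bounded and have bounded integrals, so the integral over $z_*$ is bounded. This stays true with an extra factor $\delta(z_*)^{-a}$, $a<1$. Lemma \ref{l:power} bounds the remaining integrals whenever \eqref{e:power} holds. By \eqref{e:count} it holds when all $a_e=1$. So every planar or directed diagram is $O(1)$.

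{\bf Legs and gaps.} Replace the legs by directed ones, one at a time. Then enlarge the domain of each vertex from $S$ to $\tilde S$. By \eqref{e:leg1}, and since $\delta\le3h$ on $\tilde S\setminus S$, each error has a factor $C(h/\delta(z))^{1-\eta}$ at one vertex. Taking that vertex as a root shows that the error is $O(h^{1-\eta})$.

{\bf Edges.} Write $G=q+(G-q)$ on every edge and expand. Call the edges carrying $G-q$ \emph{marked}. The term with no marked edge is the directed diagram. By \eqref{e:count}, two vertices are joined by at most two edges. We call such a pair of parallel edges a \emph{bubble}.

If some marked edge is not in a bubble, apply Lemma \ref{l:green} to it with $\vartheta=2-2\eta$. Otherwise, if two marked edges lie in different bubbles, use $\vartheta=1-\eta$ on both. Use $\vartheta=0$ on all other marked edges. In both cases the exponents on any two vertices sum to less than $3$. On larger sets \eqref{e:power} follows from \eqref{e:count}, since the total increase is less than $2$. So these terms are $O(\eps^{2-2\eta})$.

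In the remaining terms all marked edges lie in one bubble, with vertices $v$ and $w$. Summing over the markings gives this bubble the factor $b_+(z_w-z_v)$ if both paths cross it from $v$ to $w$. If they cross it in opposite directions, the factor is $b_-(z_w-z_v)$. All other edges carry $q$.

{\bf Contracting the bubble.} Besides the bubble, $z_w$ appears in two edges or legs and in $\one_{\tilde S}(z_w)$. Replace $z_w$ by $z_v$ in these two factors, one at a time. Then replace the indicator by $\one(|y_w-y_v|\le3)$. We claim that each step costs $O(\eps^{2-2\eta})$.

For an edge, use
\[
|q(z')-q(z)|\le C\|z'-z\|^{1-\eta}\big(\|z\|^{-2+\eta}+\|z'\|^{-2+\eta}\big).
\]
This follows from the mean value theorem if $\|z'-z\|\le\|z\|/2$, and from Lemma \ref{l:green} otherwise. The two terms may be given the factors $e^{-B|x|}$ and $e^{-B|x'|}$, at the price of $e^{B|x'-x|}$, which the bubble absorbs. For a leg, use \eqref{e:leg2} with root $v$. The two indicators differ only if $\|z_w-z_v\|\ge\sqrt{\delta(z_v)}$, so they are handled like a leg.

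In each case we gain $\|z_w-z_v\|^{1-\eta}$. Together with \eqref{e:b} for $\vartheta=2-2\eta$, this turns the bubble into $\eps^{2-2\eta}$ times a single edge of exponent $3-\eta$. At most one other edge has its exponent raised by $1-\eta$.

It remains to check \eqref{e:power}. Merging $v$ and $w$ and deleting the bubble gives another diagram, the \emph{contraction}, which also satisfies \eqref{e:count}. So a set $\mathcal V$ that does not contain both $v$ and $w$ has total exponent at most $2(|\mathcal V|-1)+1-\eta$. The set $\{v,w\}$ has total $3-\eta$. A larger set containing both has total at most $2(|\mathcal V|-2)+4-2\eta$. Each is less than $3(|\mathcal V|-1)$, which proves the claim.

After these steps, the term equals $\int_{|y|\le3}b_\pm$ times the value of the directed contraction. A bubble matches two consecutive variables of one factor with two consecutive variables of another. Exchanging their partners is a bijection between diagrams with a chosen bubble of type $+$ and those with a chosen bubble of type $-$, and it preserves the contraction. By Lemma \ref{l:cancel}, each such pair of terms sums to $O(\eps^2)$.
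\end{proof}

\section{Products of tame kernels}\label{s:harnack}

The next lemma is deterministic. It is a positive temperature relative of the logarithmic bounds on the velocity of action minimizers in \citet{KKS}. Let $\chi_b(x)=e^{-|x-b|}$.

\begin{lemma}\label{l:harnack}
Let $K_1,\dots,K_k$, with $k\le Cn$, be tame kernels for blocks of total height $t$.
\begin{enumerate}
\item The function $K_1\cdots K_k\chi_b$ is regular, with an absolute constant $C_0$.
\item If $t\ge cn$, $|a-b|=o(n)$ and $|b'-b|\le1$, then
\[
c\le\frac{(K_1\cdots K_k)(a,b')}{\langle\chi_a,K_1\cdots K_k\chi_b\rangle}\le C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be $\chi_b$ or a Dirac mass. Put $g=\log K_1\cdots K_k\psi$, $g_0=\log q_t*\psi$ and $\lambda=\sigma^{1/4}$. For each $j\le k$, the function $g$ is within $j\lambda^2$ of a function $\log q_s*\varphi$ with $s\ge j/4$ and $\varphi\ge0$. The latter has second derivative at least $-1/s$. Hence
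\[
g(x+2v)-2g(x+v)+g(x)\ge-4v^2/j-4j\lambda^2 .
\]
Let $m(v)=(g(x+v)-g(x))/|v|$. For $1\le|v|\le k\lambda$, the choice $j=\lceil|v|/\lambda\rceil$ gives $m(v)\le m(2v)+6\lambda$. Double $v$ until its modulus exceeds $k\lambda$, and then use $|g-g_0|\le k\lambda^2$. Since $\lambda\log k\to0$, we get for all $x$ and $|v|\ge1$
\[
m(v)\le o(1)+\sup\{|g_0'(x')|:|x'-x|\le\max(|v|,2k\lambda)\}.
\]
Points at distance less than $1$ are compared through a third point. For $\psi=\chi_b$ we have $|g_0'|\le1$, which proves (1).

For a Dirac mass at $x'$ we have $g_0'(x)=(x'-x)/t$. Transposes of tame kernels are tame, so the bound applies in both variables of $\mathcal K=K_1\cdots K_k$. For $|x-a|,|x'-b|\le t/10$ it gives
\[
|\log\mathcal K(x,x')-\log\mathcal K(a,b)|\le C+\tfrac12(|x-a|+|x'-b|).
\]
All other $(x,x')$ contribute at most $Ce^{k\lambda^2-t/10}$ to $\langle\chi_a,\mathcal K\chi_b\rangle$, whereas $\mathcal K(a,b)\ge e^{-k\lambda^2}q_t(b-a)=e^{-o(n)}$. This proves (2).
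\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorems \ref{t:tw} and \ref{t:dl}}
Consider one of the pairs of endpoints. Translate vertically so that the bridge $Q$ runs from $(a,0)$ to $(b,t)$ in time $t$. It crosses blocks $1,\dots,k$, with heights $d_i$ and block kernels $K_i$. Put
\[
\mathcal U=p_t(b-a,t)Z(Q),\qquad\psi_i=K_{i+1}\cdots K_k\chi_b,\qquad\cZ=\langle\chi_a,\psi_0\rangle .
\]
By Lemma \ref{l:harnack} the $\psi_i$ are regular, so $\psi_{i-1}\ge c\psi_i$. Also $\cZ\ge e^{-o(n)}$. We first show that whp
\begin{equation}\label{e:sandwich}
|\log\mathcal U-\log\cZ|\le C\Lambda^5(nh+1)=o(T^{1/3}).
\end{equation}

\noindent{\bf Upper bound.}
Let $U$ be the part of $\cN$ above the first block, and let $\Pi'$ be fine enough for Lemma \ref{l:sup} in blocks $2,\dots,k-1$. By \eqref{e:markov} it suffices to bound $p_t(b-a,t)Z_U^{\Pi'}(Q)$. Paths whose horizontal coordinate leaves $[-n^2,n^2]$ have probability at most $e^{-cn^3}$, so whp they contribute less than $\cZ$.

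Cut the other paths when they first reach the tops of blocks $1,\dots,k-1$. Bound the weight by the product of the weights of the $k$ pieces. The first piece has weight $1$, and its density satisfies $\sup_\tau f\le C\eps^{-1}\chi_a(x_1)$. After using this bound, we may integrate the other $k-1$ durations freely over $(0,\infty)$. The result is at most
\[
C\eps^{-1}\int_{[-n^2,n^2]^{k-1}}\chi_a(x_1)\prod_{i=2}^{k-1}A^{\Pi'}_{U,i}(x_{i-1},x_i)\,\psi^+(x_{k-1})\,dx .
\]
Here $\psi^+(x)=\int_0^\infty p_\tau(b-x,d_k)Z_U^{\Pi'}(Q_\tau)d\tau$, where $Q_\tau$ is the bridge from $(x,t-d_k)$ to $(b,t)$ in time $\tau$.

We have $E\psi^+(x)=G(b-x,d_k)\le Ce^{-2|x-b|}$. The function $\psi^+$ also satisfies \eqref{e:lip}, by the same proof. So whp
\[
\sup\psi^+/\chi_b\le C\eps^{-1}\int\psi^+/\chi_b\le N^C,
\]
and hence $\psi^+\le N^C\psi_{k-1}$. By Lemma \ref{l:sup} and regularity, whp $A^{\Pi'}_{U,i}\psi_i\le(1+C/n)\psi_{i-1}$ on $[-n^2,n^2]$ for all $2\le i<k$. Iterating gives $\mathcal U\le N^C\cZ$ whp.

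\medskip\noindent{\bf Lower bound.}
By Proposition \ref{p:gaps} it suffices to bound $p_t(b-a,t)Z_\cN(\mu)$ from below. Now cut the path when it first reaches the top of each of the $k$ blocks. Let $(x_i,\tau_i)$ be the endpoints and durations of these pieces, with $x_0=a$. A final bridge of duration $\tau_*=t-\sum\tau_i$ remains. Let
\[
\mathcal A=\{|x_k-b|\le\eps,\ \eps^2\le\tau_*\le2\eps^2\}.
\]
On $\mathcal A$ we have $p_{\tau_*}(b-x_k,0)\ge c\eps^{-3}$. Moreover, each half of the final bridge has bounded density with respect to Brownian motion with drift $(0,1)$. So with probability $1-o(1)$ this bridge is $2$-good, has diameter at most $1$, and stays in its gap.

Keep only such final bridges, and only admissible pieces before them. No height is visited by more than two admissible pieces, so the whole path is $4$-good. It also lies in $[-n^2,n^2]^2$. Different pieces meet $\cN$ in different blocks, so the weights multiply exactly. Fatou's lemma gives
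\begin{equation}\label{e:lower}
p_t(b-a,t)Z_\cN(\mu)\ge\int_{\mathcal A}\prod_{i=1}^kA_i^-(x_{i-1},x_i,\tau_i)\,dx\,d\tau .
\end{equation}

Given the noise, let $\nu$ be the probability measure with density
\[
\psi_0(a)^{-1}\chi_b(x_k)\prod_iK_i(x_{i-1},x_i)\gamma_i(\tau_i).
\]
Under $\nu$ the $\tau_i$ are independent Gaussians, independent of the Markov chain $(x_i)$. We have $\psi_0(a)\le C\cZ$ by regularity, so Lemma \ref{l:harnack}(2) gives
\[
\psi_0(a)\,\nu(\mathcal A)\ge N^{-C}\cZ,\qquad\nu(\mathcal A)\ge N^{-C}.
\]

Let $\mathcal B$ be the event that $A_i^-\ge(1-1/n)K_i\gamma_i(1+\theta_i)$ at $(x_{i-1},x_i,\tau_i)$ for all $i$. The transition densities of the chain are at most $C_0e^{2|x'-x|}K_i(x,x')$. So each $x_i$, $i\ge1$, has bounded density, and leaves $[-n^2,n^2]$ with negligible probability. Where the $i$th inequality fails,
\[
K_i\gamma_i\le2n\,|A_i^--K_i\gamma_i(1+\theta_i)| .
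\]
Proposition \ref{p:block} now gives $E\nu(\mathcal B^c)\le Cn^4N^{-D}$. For large $D$ it follows that $\nu(\mathcal B^c\mid\mathcal A)\le1/n$ whp.

Given $\tau_*$, the variable $\tau_i$ is Gaussian with mean $d_i(1-\tau_*/t)$ and variance $\eps^2d_i(1-d_i/t)$. On $\mathcal A$ this law is within $C/n$ of $\gamma_i$ in total variation. Since $\int\theta_i\gamma_i\,d\tau=0$, we get $|E_\nu[\theta_i\mid\mathcal A\cap\mathcal B]|\le C/n$. By Jensen's inequality and $\log(1+\theta)\ge\theta-\theta^2$,
\[
\log E_\nu\Big[\prod_i(1+\theta_i)\,\Big|\,\mathcal A\cap\mathcal B\Big]\ge-C-Cn\eps^2\Lambda^6 .
\]
As $\chi_b\le1$, the right side of \eqref{e:lower} is whp at least $N^{-C}e^{-Cnh\Lambda^5}\cZ$. This proves \eqref{e:sandwich}.

\medskip\noindent{\bf Replacing the blocks.}
Index the pairs by $j$. Define $\tilde\cZ_j$ like $\cZ_j$, using the directed kernels $\tilde K_i$. Let $F$ be a smooth function with compact support. We claim that for any constants $c_j$,
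\begin{equation}\label{e:lind}
\Big|EF\Big(\Big(\frac{\log\cZ_j-c_j}{T^{1/3}}\Big)_j\Big)-EF\Big(\Big(\frac{\log\tilde\cZ_j-c_j}{T^{1/3}}\Big)_j\Big)\Big|\le\frac{Cnh^{1-\eta}}{T^{1/3}} .
\end{equation}
Replace $K$ by $\tilde K$ in one block at a time, and condition on the noise in all other blocks. For a pair $j$ that crosses the current block, the partition function is a constant times $X_j=\langle\phi_j,K\varphi_j\rangle$. After the replacement it is the same constant times $\tilde X_j=\langle\phi_j,\tilde K\varphi_j\rangle$. The functions $\phi_j,\varphi_j$ are determined by the other blocks, and they are regular by Lemma \ref{l:harnack}.

Normalize them by $\langle\phi_j,q_d*\varphi_j\rangle=1$. Then $\int\phi_j\varphi_j\le C$, and $X_j,\tilde X_j$ lie within $2\sqrt\sigma$ of $1$. Expand $F$ in the variables $X_j-1$ to a fixed order $m$ with $\sigma^{m/2}\le h$. The nonconstant coefficients are $O(T^{-1/3})$, and the remainder is $O(hT^{-1/3})$.

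By Proposition \ref{p:block}, $X_j-\langle\phi_j,A^{(M)}\varphi_j\rangle$ is $O(N^{-D})$ in $L^1$. Its moments are bounded by Proposition \ref{p:moments}, so it is $O(N^{-D/3})$ in $L^2$. The same holds for $\tilde X_j$, by Lemma \ref{l:directed}. For large $D$, Proposition \ref{p:moments} then shows that the mixed moments of $(X_j)$ and $(\tilde X_j)$ up to order $m$ differ by $O(h^{1-\eta})$. Summing over the $O(n)$ blocks proves \eqref{e:lind}. Its right side tends to zero by \eqref{e:budget}.

\medskip\noindent{\bf The directed limit.}
By the Chapman--Kolmogorov identity, $z_\sigma(a,0;b,t)=(\tilde A_1\cdots\tilde A_k)(a,b)$. By Lemma \ref{l:directed}, whp this differs from $(\tilde K_1\cdots\tilde K_k)(a,b)$ only through intermediate points outside $[-n^2,n^2]$. In both products their expected contribution is at most $e^{-cn^3}$. So Lemma \ref{l:harnack}(2) gives $\log\tilde\cZ=\log z_\sigma(a,0;b,t)+O(1)$ whp.

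Return to the variables of Theorem \ref{t:dl}. By \eqref{e:u},
\[
\log u\big((x,s)_N;(y,t)_N;N(t-s)\big)+\tfrac12(t-s)N^{2\kappa-1}=\log\mathcal U+O(\log N).
\]
The field $z_\sigma(a,s;b,t)$ has the law of $\sigma^2z_1(\sigma^2a,\sigma^4s;\sigma^2b,\sigma^4t)$. This scaling takes the point \eqref{e:points} to $(2^{1/3}T^{2/3}x,Ts)$. Theorem \ref{t:dl} now follows from \eqref{e:sandwich}, \eqref{e:lind} and \eqref{e:wu}. Since $\mathcal L(0,0;0,1)$ has the GUE Tracy--Widom law, Theorem \ref{t:tw} follows too.\qed

\subsection{Proof of Theorem \ref{t:clt}}
Rescale as in the introduction, but with $\sigma=T^{1/4}$. Then $n=1$ and $\eps=N^{1/2-\kappa}$, and $Q$ is the bridge from $(0,0)$ to $(0,1)$ in time $1$. By Lemma \ref{l:L}, restricting $Q$ to $\{L\le\Lambda\}$ changes $Z(Q)$ negligibly in $L^1$.

Apply \eqref{e:chaos} and Lemmas \ref{l:alpha} and \ref{l:L} to the restricted partition function. Its chaoses of order at least two have total $L^2$ norm $O(\sigma^2\Lambda)$. By Cauchy--Schwarz, those of order zero and one differ negligibly from $1$ and $\sigma I_1(\rho_1)$, where $\rho_1$ is the one-point density of $Q$. So $(Z(Q)-1)/\sigma-I_1(\rho_1)\to0$ in probability.

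The variable $I_1(\rho_1)$ is a centered Gaussian. With $v=s(1-s)$ and $v'=s'(1-s')$, its variance is
\[
\int_0^1\!\!\int_0^1q_{v+v'}(0)\,q_{\eps^2(v+v')}(s-s')\,ds'\,ds .
\]
The inner integral tends to $(4\pi v)^{-1/2}$. It is at most $Cv^{-1/2}(1+|\log v|)$, because $v+v'\in[v,3v]$ when $|s-s'|\le v$, and the second factor is always at most $1/|s-s'|$. By dominated convergence the variance tends to $\sqrt\pi/2$. Since $\sigma\to0$, the variable $\sigma^{-1}\log Z(Q)$ has the same Gaussian limit as $(Z(Q)-1)/\sigma$. The theorem follows from \eqref{e:u}.\qed

\end{document}
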